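\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,enumerate,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[Orthotropic Laplacians of mixed order and mixed growth]{Regularity for fractional orthotropic Laplacians of mixed order and mixed growth: the sharp range}
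\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider sums of one-dimensional $p_k$-Laplacians of orders $s_k\in(0,1]$ with bounded measurable coefficients. If all $s_k<1$, we obtain a weak Harnack inequality and a local H\"older estimate for arbitrary exponents $p_k>1$. We determine exactly when the H\"older estimate survives as some orders tend to one. In particular, bounded solutions to $\sum_k\partial_k(a_k|\partial_ku|^{p_k-2}\partial_ku)=0$ are continuous for all measurable elliptic coefficients if and only if $1/p_{\min}+\sum_{p_k>p_{\min}}1/p_k\le1$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of weak solutions to
\begin{equation}\label{eq:PDE}
-\sum_{k=1}^nL_ku=f
\end{equation}
in a cube $Q_R=(-R,R)^n$, where $L_k$ acts in the $k$-th variable and has its own order $s_k$ and its own growth exponent $p_k$. The parameters range over
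\[
(\bs,\bp)\in\cP:=(0,1]^n\times(1,\infty)^n.
\]
Set $J_k(t)=|t|^{p_k-2}t$ and
\[
\mu_k(x,\d y)=s_k(1-s_k)|x_k-y_k|^{-1-s_kp_k}\,\d y_k\prod_{i\ne k}\delta_{x_i}(\d y_i),
\]
so that $\mu_k=0$ if $s_k=1$. The operators are
\[
L_ku(x)=\begin{cases}
2\,\mathrm{PV}\displaystyle\int_{\R^n}J_k(u(y)-u(x))\,a_k(x,y)\,\mu_k(x,\d y)&\text{if }s_k<1,\\[2mm]
\partial_k\big(a_k(x)J_k(\partial_ku(x))\big)&\text{if }s_k=1.
\end{cases}
\]
Throughout, the coefficients $a_k$ are measurable with values in $[\Lambda^{-1},\Lambda]$, and $a_k(x,y)=a_k(y,x)$ if $s_k<1$.

If $p_1=\dots=p_n$ and all $s_k<1$, then $\sum_k\mu_k$ is the measure $\mu_{\mathrm{axes}}$ of Chaker and Kim \cite{CK}. They proved a weak Harnack inequality and a H\"older estimate whose constants stay bounded as the orders tend to one. We ask what becomes of these theorems when the exponents differ. The equation is then no longer homogeneous, and the rectangles adapted to it change shape with the size of the solution. Hence there is no fixed metric in which to apply the John--Nirenberg inequality. The answer is governed by the following number.

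\begin{definition}
For $(\bs,\bp)\in\cP$ let $I=\{k:s_k=1\}$ be the set of local directions. Put $\beta=0$ if $I=\emptyset$, and otherwise
\[
\beta=\frac1P+\sum_{k\in I,\ p_k>P}\frac1{p_k},\qquad\text{where }P=\min_{k\in I}p_k.
\]
The pair $(\bs,\bp)$ is \emph{admissible} if $\beta\le1$.
\end{definition}

The smallest local exponent is counted only once, whatever its multiplicity, and the nonlocal directions are not counted at all. Thus a pair is admissible if all $s_k<1$, or if all $p_k$ are equal. For $\bs=(1,\dots,1)$, the exponents $(2,\dots,2,3)$ are admissible in every dimension, but $(2,3,3)$ are not.

To define weak solutions, let $\cE=\sum_k\cE_k$, where for $s_k<1$
\begin{align*}
\cE_k(u,\varphi)&=\int_{\R^n}\int_{\R^n}J_k(u(x)-u(y))(\varphi(x)-\varphi(y))\,a_k(x,y)\,\mu_k(x,\d y)\,\d x,\\
[u]_{k,\Omega}^{p_k}&=\int_\Omega\int_{\R^n}|u(x)-u(y)|^{p_k}\,\mu_k(x,\d y)\,\d x.
\end{align*}
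For $s_k=1$ let $\cE_k(u,\varphi)=\int a_kJ_k(\partial_ku)\partial_k\varphi\,\d x$ and $[u]_{k,\Omega}=\|\partial_ku\|_{L^{p_k}(\Omega)}$. We abbreviate $[u]_k=[u]_{k,\R^n}$.

\begin{definition}
Let $\Omega\subset\R^n$ be open and bounded. A \emph{test function} is a bounded function $\varphi$ with compact support in $\Omega$ and $[\varphi]_k<\infty$ for all $k$. Let $u:\R^n\to\R$ be measurable with $u\in L^1(\Omega)$ and $[u]_{k,\Omega}<\infty$ for all $k$. Then $u$ is a \emph{weak supersolution} to \eqref{eq:PDE} in $\Omega$ if $\cE(u,\varphi)\ge\int f\varphi$ for all test functions $\varphi\ge0$. It is a \emph{weak solution} if equality holds for all test functions.
\end{definition}

Infima and oscillations are understood in the essential sense. We write
\[
B=\sum_{k=1}^n\frac1{s_kp_k},\qquad T[v](x)=\sum_{k=1}^n\int_{\R^n}|v(y)|^{p_k-1}\,\mu_k(x,\d y).
\]
The tail $T[v](x)$ is used only for functions $v$ that vanish near $x$. Constants never depend on $u$, $f$ or the particular coefficients. A constant in a statement about $(\bs,\bp)$ is called \emph{robust} if the statement holds, with this same constant, for all pairs in a neighborhood of $(\bs,\bp)$ in $\cP$. The neighborhood may depend on the other fixed parameters, in particular on $\Lambda$.

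\begin{theorem}[Weak Harnack inequality]\label{thm:WHI}
Let $(\bs,\bp)\in\cP$, $\Lambda\ge1$ and $\max\{1,B\}<q<\infty$.
\begin{enumerate}[\upshape(i)]
\item Assume that $s_k<1$ for all $k$, and let
\[
0<p_0<\frac{(p_{\min}-1)^n}{n\,(p_{\max}-1)^{n-1}}.
\]
There is $C=C(\bs,\bp,\Lambda,q,p_0)$ with the following property. If $u$ is a weak supersolution in $Q_4$ with $u\ge0$ in $Q_4$ and $\||f|+T[u_-]\|_{L^q(Q_3)}\le1$, then
\[
\inf_{Q_1}u<1\quad\Longrightarrow\quad\int_{Q_2}u^{p_0}\,\d x\le C.
\]
\item Assume that $(\bs,\bp)$ is admissible, and let $\varepsilon>0$. There is a robust $K\ge4$ with the following property. If $u$ is a weak supersolution in $Q_{2K}$ with $u\ge0$ in $Q_{2K}$ and $\||f|+T[u_-]\|_{L^q(Q_K)}\le1/K$, then
\[
\inf_{Q_1}u<1\quad\Longrightarrow\quad|Q_1\cap\{u\ge K\}|<\varepsilon|Q_1|.
\]
\end{enumerate}
\end{theorem}

Versions at other levels and scales follow from \eqref{eq:scaling} below. For equal exponents, homogeneity turns (i) into a weak Harnack inequality of the usual form. For different exponents, the integral bound in (i) does not extend to all admissible pairs; see Remark~\ref{rem:noLp}. The weaker conclusion in (ii) is enough for our main result.

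\begin{theorem}[Local H\"older estimate]\label{thm:Holder}
Let $(\bs,\bp)$ be admissible, $\Lambda\ge1$ and $\max\{1,B\}<q<\infty$. There is a robust $\alpha\in(0,1)$, and for each $H>0$ there is a robust $C>0$, such that every weak solution $u$ to \eqref{eq:PDE} in $Q_1$ with
\[
\|u\|_{L^\infty(Q_1)}+\big\||f|+T[u\one_{\R^n\setminus Q_1}]\big\|_{L^q(Q_{3/4})}\le H
\]
satisfies $\|u\|_{C^\alpha(\overline Q_{1/2})}\le C$.
\end{theorem}

Admissibility is also necessary.

\begin{theorem}[Sharpness]\label{thm:sharp}
Suppose that $(\bs,\bp)\in\cP$ is not admissible. For $f=0$ and some $\Lambda\ge1$, the following holds.
\begin{enumerate}[\upshape(i)]
\item There are coefficients and a weak solution $u\in L^\infty(\R^n)$ in $Q_1$ with $\inf_{R>0}\osc_{Q_R}u>0$.
\item There are orders $\bs^j\in(0,1)^n$ with $\bs^j\to\bs$, coefficients $a_k^j$, and corresponding weak solutions $u_j$ in $Q_1$, such that $(u_j)$ is bounded in $L^\infty(\R^n)$ but not equicontinuous in $Q_{1/2}$.
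\end{enumerate}
\end{theorem}

Let us compare these statements with \cite[Theorems 1.4 and 1.5]{CK}. If all $p_k=p$, then $[s_0,1]^n\times\{\bp\}$ is a compact set of admissible pairs. So Theorem~\ref{thm:Holder} gives a H\"older estimate for the kernels $a(x,y)\mu_{\mathrm{axes}}(x,\d y)$ that is uniform as the orders tend to one, and $q>B$ is the integrability condition on $f$ used in \cite{CK}. The assumption $B>1$ of \cite{CK} is not needed, and global boundedness is relaxed to local boundedness and a tail in $L^q$. The main gain is that the $p_k$ are arbitrary. In two respects we obtain less. The paper \cite{CK} also covers measures whose energies are merely comparable to that of $\mu_{\mathrm{axes}}$, and we do not treat those. Moreover, our robust constants come from compactness and are not explicit.

We now turn to other related work. The linear theory for singular anisotropic kernels is developed in \cite{DK,ChKa}, and Harnack inequalities with tails for $\mu_{\mathrm{axes}}$ appear in \cite{KW}. Schleef \cite{Sch} recently proved H\"older estimates with tails for general measures and Orlicz growth, where a single growth function serves all directions. Nonlocal operators with direction-dependent exponents are studied from a variational point of view in \cite{CKW,CF}. We know of no earlier continuity result for them with arbitrary exponents and measurable coefficients.

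For $\bs=(1,\dots,1)$, continuity of bounded solutions is a long-standing question; see \cite{MV} and the introduction of \cite{SSY}. Boundedness has to be assumed because of Giaquinta's example \cite{Gia}. Continuity is known if $\sum_k1/p_k\le1$; see \cite[Remark 2]{DGV} and \cite{CHS}. DiBenedetto, Gianazza and Vespri \cite{DGV} proved H\"older continuity if $p_{\max}-p_{\min}$ is small in terms of the data, including $\Lambda$. Theorem~\ref{thm:Holder} covers both ranges, the second by robustness in $\bp$. Together with Theorem~\ref{thm:sharp}, it decides for every $\bp$ whether continuity holds for all coefficients.

There are also regularity results for special equations with two distinct exponents \cite{LS,DMV,LSV,BCSV}, some of which concern exponents that are not admissible. In \cite{BCSV} the operator is the exact Laplacian in one group of variables. For \cite{LS,DMV,LSV} we rely on the accounts in \cite{DGV,SSY}, which list the exponents but not the precise structure conditions. Theorem~\ref{thm:sharp} shows that, for $\beta>1$, such results cannot hold in the class where every $a_k$ is only measurable and $\Lambda$ is arbitrary.

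Our proofs use several known ideas. The intrinsic rectangles and the De Giorgi lemma in them are as in \cite{DGV}. The additional term in the nonlocal Caccioppoli inequality was exploited in \cite{CCV,Coz}, and was combined with intrinsic scaling in \cite{Liao}. Chains of axis-parallel steps are used as in \cite{ChKa,CK}. The main new step for the positive results is a Liouville-type theorem for limits of supersolutions, Proposition~\ref{prop:Liouville}. For Theorem~\ref{thm:sharp} we construct an explicit discontinuous function together with a divergence-free flux. We then make the relation between them diagonal by convex integration, a technique used for elliptic equations in \cite{MS,AFS}.

\subsection*{Outline}
Section~\ref{sec:aux} contains functional inequalities and energy estimates. Theorems~\ref{thm:WHI}, \ref{thm:Holder} and \ref{thm:sharp} are proved in Sections~\ref{sec:WHI}, \ref{sec:Holder} and \ref{sec:counter}. Two algebraic lemmas are deferred to Appendix~\ref{app:alg}, and the limit $s\nearrow1$ to Appendix~\ref{app:conv}.

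\section{Auxiliary results}\label{sec:aux}

Given $(\bs,\bp)$ and $q$, fix $s_0,\kappa>0$ and $m$ such that
\[
s_k\ge s_0,\qquad p_k\le m,\qquad 1/B-1/q\ge\kappa
\]
hold in a neighborhood of $(\bs,\bp)$. Except in Lemma~\ref{lem:Morrey}, the constants of this section depend only on $n,\Lambda,q,s_0,m,\kappa$.

For $x_0\in\R^n$ and $\lambda,r>0$ let $\rho$ be the diagonal matrix with entries $\rho_k=(\lambda^{p_k}r)^{1/(s_kp_k)}$, and set
\[
M_r^\lambda(x_0)=x_0+\rho Q_1,\qquad S_{x_0,\lambda,r}u(x)=\lambda^{-1}u(x_0+\rho x).
\]
The maps $S=S_{x_0,\lambda,r}$ form a group that contains the translations. Note that $\lambda^{1-p_k}\rho_k^{s_kp_k}=\lambda r$ for every $k$. Hence, if $u$ is a weak (super)solution in $\Omega$, then $Su$ is one in $\rho^{-1}(\Omega-x_0)$, with the same $\Lambda$ and with right-hand side $\tilde f$, where
\begin{equation}\label{eq:scaling}
\tilde f(x)=\lambda r\,f(x_0+\rho x),\qquad T[(Su)_-](x)=\lambda r\,T[u_-](x_0+\rho x).
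\end{equation}
We also record that
\begin{equation}\label{eq:mu}
\int_{\R^n}(1\wedge|x-y|)^{p_k}\mu_k(x,\d y)\le2,\qquad\mu_k(x,\{y:|x-y|\ge t\})\le2t^{-s_0}\quad(t\ge1).
\end{equation}

\subsection{Functional inequalities}
The following known estimate takes the place of a Sobolev inequality. Its proof uses the same subdivision as \cite[Lemma 2.4]{CK}.

\begin{lemma}\label{lem:transl}
For $\varphi\in L^{p_k}(\R^n)$ and $h\in\R$ we have $\|\varphi(\cdot+he_k)-\varphi\|_{L^{p_k}(\R^n)}\le C|h|^{s_k}[\varphi]_k$.
\end{lemma}

\begin{proof}
The case $s_k=1$ is classical. Let $s=s_k<1$, $p=p_k$, $h>0$, and denote the left-hand side by $\omega(h)$. This function is even and subadditive. Averaging $\omega(t)^p\le2^{p-1}(\omega(\tau)^p+\omega(t-\tau)^p)$ over $\tau\in(0,t)$ gives $\omega(t)^p\le2^pt^{-1}\int_0^t\omega^p$. For $0<t<h$ and $N=\lceil h/t\rceil\le2h/t$ we obtain
\[
\omega(h)^p\le N^p\omega(h/N)^p\le2^{2p+1}h^pt^{-p-1}\int_0^t\omega(\tau)^p\,\d\tau.
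\]
Multiply by $t^{p(1-s)-1}$ and integrate over $t\in(0,h)$. This yields
\[
\frac{h^{p(1-s)}}{p(1-s)}\,\omega(h)^p\le2^{2p+1}h^p\int_0^\infty\frac{\omega(\tau)^p}{\tau^{1+sp}}\,\d\tau=\frac{4^ph^p}{s(1-s)}[\varphi]_k^p.\qedhere
\]
\end{proof}

We shall use the strong differentiation theorem \cite{JMZ}: if $g$ is bounded and measurable, then for almost every $y$ the averages of $g$ over axis-parallel rectangles containing $y$ tend to $g(y)$ as their diameters tend to zero. The next lemma is a form of the anisotropic Morrey inequality.

\begin{lemma}\label{lem:Morrey}
Let $Y$ be a set of indices with $b=\sum_{k\in Y}1/p_k<1$, and let $R\subset\R^Y$ be an open axis-parallel rectangle with sides $t^{1/p_k}$. If $g\in L^\infty(R)$ and $G=\sum_{k\in Y}\int_R|\partial_kg|^{p_k}<\infty$, then
\[
\osc_Rg\le C(\bp)\sum_{k\in Y}(t^{1-b}G)^{1/p_k}.
\]
\end{lemma}

\begin{proof}
For $y\in R$ choose rectangles $R=R_0\supset R_1\supset\cdots$ containing $y$, with sides $(2^{-i}t)^{1/p_k}$. Denote the averages of $g$ over them by $g_i$. By the inequalities of Poincar\'e and H\"older,
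\[
|g_{i+1}-g_i|\le C\sum_{k\in Y}(2^{-i}t)^{1/p_k}\fint_{R_i}|\partial_kg|\le C\sum_{k\in Y}\big((2^{-i}t)^{1-b}G\big)^{1/p_k}.
\]
Summing over $i$ bounds $|g(y)-g_0|$ for almost every $y$.
\end{proof}

\subsection{Energy estimates}
We call $u$ a \emph{normalized supersolution} if it is a weak supersolution in $Q_4$ with $u\ge0$ in $Q_4$ and $\||f|+T[u_-]\|_{L^q(Q_3)}\le1$.

\begin{lemma}\label{lem:Cacc}
Let $u$ be a normalized supersolution, $v=u_+$ and $\ell\ge1$. Let $\psi:\R^n\to[0,\ell]$ be $\ell$-Lipschitz and vanish outside $Q_3$. Then $\varphi=(\psi-v)_+$ satisfies, for every $k$,
\[
[\varphi]_k^{p_k}+\int_{\R^n}\int_{\R^n}\varphi(x)\,(v(y)-\psi(y))_+^{p_k-1}\mu_k(x,\d y)\,\d x\le C\ell^{p_{\max}}|\{\varphi>0\}|^{1-1/q}.
\]
\end{lemma}

\begin{proof}
The function $\varphi$ is a test function with $0\le\varphi\le\ell$, and $A=\{\varphi>0\}\subset Q_3$. The integrands of $\cE(u,\varphi)$ and $\cE(v,\varphi)$ differ only if $x\in A$ and $u(y)<0$, or vice versa. In that case $0\le u(x)\le\ell$ and $|x-y|\ge1$. By \eqref{eq:mu},
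\[
\cE(u,\varphi)-\cE(v,\varphi)\le C\ell\int_A\big(\ell^{p_{\max}-1}+T[u_-]\big)\,\d x.
\]
Since $\cE(u,\varphi)\ge-\ell\int_A|f|$, H\"older's inequality gives $-\cE(v,\varphi)\le C\ell^{p_{\max}}|A|^{1-1/q}$.

Put $w=\psi-v$. For $s_k<1$, Lemma~\ref{lem:alg1} and \eqref{eq:mu} yield
\[
-\cE_k(v,\varphi)\ge c\int_{\R^n}\int_{\R^n}|\varphi(x)-\varphi(y)|\,|w(x)-w(y)|^{p_k-1}\mu_k(x,\d y)\,\d x-C\ell^{p_k}|A|.
\]
The integrand dominates both $|\varphi(x)-\varphi(y)|^{p_k}$ and $\varphi(x)w_-(y)^{p_k-1}$. For $s_k=1$, we apply \eqref{eq:convex} on $A$ with $a=\partial_kv$ and $b=\partial_k\psi$, and get $-\cE_k(v,\varphi)\ge c[\varphi]_k^{p_k}-C\ell^{p_k}|A|$. Summing over $k$ finishes the proof.
\end{proof}

The choice $\psi=\ell\,(1\wedge(3-|x|_\infty)_+)$ gives in particular
\begin{equation}\label{eq:good}
\int_{Q_2}\int_{\R^n}(\ell-v(x))_+(v(y)-\ell)_+^{p_k-1}\mu_k(x,\d y)\,\d x\le C\ell^{p_{\max}}\qquad(\ell\ge1).
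\end{equation}

\begin{lemma}\label{lem:P}
There are $C_0,\nu>0$ such that, for every normalized supersolution $u$, the function $v=u_+$ has the following properties for all $k$:
\begin{enumerate}[\upshape({P}1)]
\item $\int_{Q_1}|(v\wedge1)(x+he_k)-(v\wedge1)(x)|^{p_k}\,\d x\le C_0|h|^{s_kp_k}$ for $|h|\le1$;
\item $\int_{Q_2}\int_{\R^n}(3-v(x))_+(v(y)-3)_+^{p_k-1}\mu_k(x,\d y)\,\d x\le C_0$;
\item if $|Q_2\cap\{v\le2\}|<\nu$, then $v\ge1$ a.e.\ in $Q_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the above $\psi$ with $\ell=1$ we have $\varphi=1-v\wedge1$ in $Q_2$. So (P1) follows from Lemmas~\ref{lem:transl} and \ref{lem:Cacc}. Property (P2) is \eqref{eq:good} with $\ell=3$.

For (P3) let $\psi_0=2(1\wedge(2-|x|_\infty)_+)$ and
\[
\psi_j=(\psi_0-1+2^{-j})_+,\qquad\varphi_j=(\psi_j-v)_+,\qquad A_j=\{\varphi_j>0\}.
\]
Then $\varphi_j\ge2^{-j-1}$ on $A_{j+1}$, and $[\varphi_j]_k^{p_k}\le C|A_j|^{1-1/q}$ by Lemma~\ref{lem:Cacc}. Suppose $|A_j|>0$. Let $t=(2|A_j|)^{1/B}$ and $\Pi=\prod_k(0,t^{1/(s_kp_k)})$, so that $|\Pi|=2|A_j|$. For each $x\in A_{j+1}$, at least half of the points $h\in\Pi$ satisfy $\varphi_j(x+h)=0$. For such $h$, pass from $x$ to $x+h$ by changing one coordinate at a time. In one of these steps $\varphi_j$ changes by at least $2^{-j-1}/n$. By Chebyshev's inequality and Lemma~\ref{lem:transl},
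\[
\tfrac12|A_{j+1}|\le\sum_{k=1}^n(2^{j+1}n)^{p_k}\fint_\Pi\|\varphi_j(\cdot+h_ke_k)-\varphi_j\|_{L^{p_k}}^{p_k}\,\d h\le C2^{mj}\,t\,|A_j|^{1-1/q}.
\]
Thus $|A_{j+1}|\le C2^{mj}|A_j|^{1+\kappa}$ if $|A_0|\le1$. Consequently $|A_j|\to0$ if $|A_0|<\nu$ and $\nu$ is small. Since $A_0\subset Q_2\cap\{v\le2\}$ and $Q_1\cap\{v<1\}\subset A_j$ for all $j$, this proves (P3).
\end{proof}

\section{Weak Harnack inequality}\label{sec:WHI}

If all directions are nonlocal, any two points are joined by $n$ jumps, and \eqref{eq:good} controls each jump.

\begin{proof}[Proof of Theorem~\ref{thm:WHI}(i)]
By (P3) we have $|Q_2\cap\{u\le2\}|\ge\nu$. For $t\ge4^{p_{\max}}$ define levels by
\[
\ell_0=2,\qquad\ell_k^{p_k-1}=t\,\ell_{k-1}^{p_{\max}-1}\quad(k=1,\dots,n).
\]
Then $\ell_k\ge4\ell_{k-1}$, and $\ell_n=c(\bp)t^\gamma$ with
\[
0<\gamma\le\sum_{i=0}^{n-1}\frac{(p_{\max}-1)^i}{(p_{\min}-1)^{i+1}}<\frac1{p_0}.
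\]
For $x,y\in Q_2$ put $z^k=(y_1,\dots,y_k,x_{k+1},\dots,x_n)$. If $u(x)\le\ell_0$ and $u(y)>\ell_n$, then $u(z^{k-1})\le\ell_{k-1}$ and $u(z^k)>\ell_k$ for some $k$. For fixed $k$, the set of pairs $(x,y)$ with the latter property has measure
\[
4^{n-1}\int_{Q_2\cap\{u\le\ell_{k-1}\}}\big|\{h:z+he_k\in Q_2,\ u(z+he_k)>\ell_k\}\big|\,\d z\le\frac{C}{1-s_k}\,\frac{\ell_{k-1}^{p_{\max}-1}}{\ell_k^{p_k-1}}=\frac{C}{(1-s_k)t},
\]
by \eqref{eq:good} with $\ell=2\ell_{k-1}$. Hence $\nu\,|Q_2\cap\{u>ct^\gamma\}|\le C/t$, and the assertion follows from $\gamma p_0<1$.
\end{proof}

For part (ii) we study limits of supersolutions, which may take the value $\infty$. We use the convention $0\cdot\infty=0$, and keep $C_0$ and $\nu$ fixed.

\begin{definition}
The class $\cS(\bs,\bp)$ consists of all measurable $v:\R^n\to[0,\infty]$ such that $S_{x_0,\lambda,r}v$ satisfies (P1)--(P3) for all $x_0\in\R^n$ and $\lambda,r>0$.
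\end{definition}

\begin{lemma}\label{lem:compact}
Let $(\bs^j,\bp^j)\to(\bs,\bp)$ in $\cP$, and denote by $S^j$ the scalings for $(\bs^j,\bp^j)$. Let $v_j:\R^n\to[0,\infty]$ be measurable. Suppose that, for each $(x_0,\lambda,r)$ and all sufficiently large $j$, the function $S^j_{x_0,\lambda,r}v_j$ satisfies {\upshape(P1)--(P3)} for $(\bs^j,\bp^j)$. Then a subsequence of $(v_j)$ converges a.e.\ to some $v\in\cS(\bs,\bp)$.
\end{lemma}

\begin{proof}
Let $\lambda,R\in\N$. Applying (P1) to $S^j_{0,\lambda,r}v_j$ with a large $r$, we find
\[
\int_{Q_R}|(v_j\wedge\lambda)(x+he_k)-(v_j\wedge\lambda)(x)|\,\d x\le C(\lambda,R)|h|^{s_0}
\]
for $|h|\le1$ and large $j$. By the Kolmogorov--Riesz theorem and a diagonal argument, $v_j\to v$ a.e.\ in $[0,\infty]$ along a subsequence.

Fix $(x_0,\lambda,r)$. The underlying affine maps converge, so the truncations of $S^jv_j$ converge in $L^1_{\mathrm{loc}}$ to those of $Sv$. Along a further subsequence, $S^jv_j\to Sv$ a.e. Fatou's lemma gives (P1) and (P2) for $Sv$. Property (P3) passes to the limit because
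\begin{equation}\label{eq:usc}
\limsup_{j\to\infty}|Q_2\cap\{S^jv_j\le2\}|\le|Q_2\cap\{Sv\le2\}|.\qedhere
\end{equation}
\end{proof}

For $w\in\cS(\bs,\bp)$ let $w_*(x)=\lim_{R\to0}\inf_{x+Q_R}w$, and note that $w_*\le w$ a.e. The zero set $Z(w)=\{w_*=0\}$ obeys a strong minimum principle in the nonlocal directions.

\begin{lemma}\label{lem:zero}
Let $w\in\cS(\bs,\bp)$.
\begin{enumerate}[\upshape(a)]
\item A point $x_0$ lies in $Z(w)$ if and only if $|Q_2\cap\{S_{x_0,\lambda,r}w\le2\}|\ge\nu$ for all $\lambda,r>0$.
\item If $x_0\in Z(w)$ and $s_k<1$, then $x_0+\R e_k\subset Z(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), necessity follows from (P3). For sufficiency let $r\to0$, which gives $w_*(x_0)\le2\lambda$ for every $\lambda>0$.

For (b), suppose that $w\ge c>0$ a.e.\ near some point $x_0+he_k$. Fix $\gamma\in(1,p_{\min})$ and let $S=S_{x_0,\lambda,r}$ with $r=\lambda^{-\gamma}$. All $\rho_i$ tend to zero as $\lambda\to0$. So for small $\lambda$ and a.e.\ $x\in Q_2$,
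\[
\int_{\R^n}(Sw(y)-3)_+^{p_k-1}\mu_k(x,\d y)=\lambda r\int_{\R^n}(w(y)-3\lambda)_+^{p_k-1}\mu_k(x_0+\rho x,\d y)\ge c'\lambda^{1-\gamma},
\]
with $c'>0$ independent of $\lambda$. Now (a) and (P2) give $\nu c'\lambda^{1-\gamma}\le C_0$, which is false for small $\lambda$.
\end{proof}

The next proposition is the only place where admissibility is used.

\begin{proposition}\label{prop:Liouville}
If $(\bs,\bp)$ is admissible and $v\in\cS(\bs,\bp)$, then either $v<\infty$ a.e.\ or $v=\infty$ a.e.
\end{proposition}

\begin{proof}
\emph{Step 1: the nonlocal directions.} Let $s_k<1$. By (P2) for the functions $S_{0,\lambda,r}v$ with $\lambda,r\in\N$, the pairs $(\xi,h)\in\R^n\times\R$ with $v(\xi)<\infty=v(\xi+he_k)$ form a null set. Therefore $\one_{\{v=\infty\}}$ is a.e.\ independent of the $k$-th variable. If $I=\emptyset$, we are done. Otherwise set
\[
X=\{k\in I:p_k=P\},\qquad Y=\{k\in I:p_k>P\},\qquad N=\{k:s_k<1\},
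\]
and write points as $(x,y,z)\in\R^X\times\R^Y\times\R^N$. If $Y$ or $N$ is empty, the corresponding factor is a point of measure one. With $b=\sum_{k\in Y}1/p_k$, admissibility reads
\begin{equation}\label{eq:adm}
P(1-b)\ge1.
\end{equation}
Up to a null set, $\{v=\infty\}=A\times\R^N$ with $A\subset\R^X\times\R^Y$. Assume that neither $A$ nor its complement is null. Then the sets
\[
D_1=\{x:|\{y:(x,y)\in A\}|>0\},\qquad D_0=\{x:|\{y:(x,y)\notin A\}|>0\}
\]
have positive measure and cover $\R^X$ up to a null set. By Fubini's theorem and a translation in $z$, we may assume that
\begin{equation}\label{eq:finite}
v_*(x,y,0)<\infty\quad\text{for a.e. }(x,y)\notin A.
\end{equation}

\emph{Step 2: blow-down.} Let $v_j=S_{0,j,j^{-P}}v\in\cS(\bs,\bp)$. For this scaling, $\rho_k=1$ if $k\in X$, and $\rho_k\to\infty$ as $j\to\infty$ if $k\in Y$. By Lemma~\ref{lem:compact}, $v_j\to w\in\cS(\bs,\bp)$ a.e.\ along a subsequence. Put $W_j=v_j\wedge1$ and $W=w\wedge1$. By (P1), for $k\in I$ these functions have weak derivatives $\partial_kW_j,\partial_kW\in L^{p_k}_{\mathrm{loc}}$, with bounds independent of $j$. Define
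\[
G(x,z)=\sum_{k\in Y}\int_{(-1,1)^Y}|\partial_kW(x,y,z)|^{p_k}\,\d y,
\]
and define $G_j$ in the same way from $W_j$. Then $G\in L^1_{\mathrm{loc}}$, and $\liminf_jG_j<\infty$ a.e.\ by Fatou's lemma. By Lemma~\ref{lem:Morrey}, for a.e.\ $(x,z)$ the function $W(x,\cdot,z)$ has a continuous representative on $(-\frac12,\frac12)^Y$, with a modulus of continuity controlled by $G(x,z)$. The same holds for $W_j$. Hence the trace $\theta(x,z)=W(x,0,z)$ is a well-defined measurable function.

\emph{Step 3: the trace.} We claim that
\begin{equation}\label{eq:trace}
\theta=1\quad\text{a.e.\ on }D_1\times\R^N,\qquad\theta=0\quad\text{a.e.\ on }D_0\times\R^N.
\end{equation}
For a.e.\ $(x,z)$, a subsequence of $W_j(x,\cdot,z)$ is equicontinuous near $y=0$, and therefore converges uniformly there to $W(x,\cdot,z)$. If $x\in D_1$, then any given neighborhood of $y=0$ meets $\{W_j(x,\cdot,z)=1\}$ in a set of positive measure once $j$ is large. This proves the first claim.

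For a.e.\ $x\in D_0$, \eqref{eq:finite} provides $y$ with $v_*(x,y,0)<\infty$. The corresponding points in the variables of $v_j$ converge to $(x,0,0)$, and at these points $(v_j)_*$ equals $v_*(x,y,0)/j$. So, for fixed $\lambda,r$ and large $j$, the infimum of $v_j$ over $M_r^\lambda(x,0,0)$ is less than $\lambda$. By (P3), \eqref{eq:usc} and Lemma~\ref{lem:zero}(a), we get $(x,0,0)\in Z(w)$. Lemma~\ref{lem:zero}(b) then gives
\begin{equation}\label{eq:inZ}
(x,0,z)\in Z(w)\quad\text{for a.e.\ }x\in D_0\text{ and all }z\in\R^N.
\end{equation}
Suppose that the second claim fails. By continuity in $y$, there are $\delta>0$ and a set $F\subset D_0\times\R^N$ of positive measure such that $w(x,y,z)>2\delta$ for $(x,z)\in F$ and a.e.\ $|y|<\delta$. Choose a point $(x,z)\in F$ that satisfies \eqref{eq:inZ} and at which $F$ has density one with respect to axis-parallel rectangles. Then $|Q_2\cap\{S_{(x,0,z),\delta,r}w\le2\}|\to0$ as $r\to0$, contradicting Lemma~\ref{lem:zero}(a). This proves \eqref{eq:trace}.

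\emph{Step 4: the trace cannot jump.} Fix $i\in X$. For $0<|h|<1$ define
\[
\Gamma_h(x,z)=G(x,z)+G(x+he_i,z)+\int_{(-1,1)^Y}\frac{|W(x+he_i,y,z)-W(x,y,z)|^P}{|h|^P}\,\d y.
\]
Since $\partial_iW\in L^P_{\mathrm{loc}}$, the functions $\Gamma_h$ converge in $L^1_{\mathrm{loc}}$ as $h\to0$. Let $t=|h|^P$, and let $R\subset\R^Y$ be the rectangle centered at $0$ with sides $t^{1/p_k}$, so that $|R|=t^b$.

Suppose that $|\theta(x+he_i,z)-\theta(x,z)|=1$. If $G(x,z)+G(x+he_i,z)\le ct^{b-1}$ with $c=c(\bp)$ small, then by Lemma~\ref{lem:Morrey} the two slices of $W$ oscillate by at most $1/4$ on $R$. They then differ by at least $1/2$ on $R$, and the last term in $\Gamma_h$ is at least $2^{-P}t^{b-1}$. In either case, by \eqref{eq:adm},
\[
\Gamma_h(x,z)\ge ct^{b-1}=c|h|^{-P(1-b)}\ge c/|h|.
\]
As $\theta$ takes only the values $0$ and $1$, it follows for every compact $E\subset\R^X\times\R^N$ that
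\[
\int_E\frac{|\theta(x+he_i,z)-\theta(x,z)|}{|h|}\,\d x\,\d z\le\frac1c\int_{E\cap\{\Gamma_h\ge c/|h|\}}\Gamma_h\,\d x\,\d z.
\]
The right-hand side tends to zero as $h\to0$, because $\Gamma_h$ converges in $L^1(E)$. Thus $\partial_i\theta=0$ in the sense of distributions for all $i\in X$. This contradicts \eqref{eq:trace}, since $D_0$ and $D_1$ both have positive measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WHI}(ii)]
If the assertion is false, there are pairs $(\bs^j,\bp^j)\to(\bs,\bp)$ and corresponding supersolutions $u_j$ that satisfy the hypotheses with $K=j$, such that
\[
\inf_{Q_1}u_j<1,\qquad|Q_1\cap\{u_j\ge j\}|\ge\varepsilon|Q_1|.
\]
For fixed $(x_0,\lambda,r)$ and large $j$, the function $S^j_{x_0,\lambda,r}u_j$ is a normalized supersolution by \eqref{eq:scaling}. By Lemmas~\ref{lem:P} and \ref{lem:compact}, a subsequence of $(u_j)_+$ converges a.e.\ to some $v\in\cS(\bs,\bp)$. We have $|Q_1\cap\{v=\infty\}|\ge\varepsilon|Q_1|$, while (P3) and \eqref{eq:usc} give $|Q_2\cap\{v\le2\}|\ge\nu$. This contradicts Proposition~\ref{prop:Liouville}.
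\end{proof}

\begin{remark}\label{rem:noLp}
For the admissible pair $\bs=(1,1,1,1)$, $\bp=(2,2,2,7)$, the conclusion of Theorem~\ref{thm:WHI}(i) fails for every $p_0>0$, even with $a_k=1$ and $f=0$. For $(x,y)\in\R^3\times\R$ let
\[
u=g(x)\phi(y),\qquad g=\delta|x|^{-1/2}+c|x|^{-a},\qquad\phi=\tfrac67\big(5^{7/6}-|y|^{7/6}\big),
\]
where $a=3/p_0$. Then $-\sum_kL_ku=g^6-\phi\Delta g$ for $x\ne0$. We have $g^6\ge\delta^5c|x|^{-a-5/2}$ and $\Delta g\le ca^2|x|^{-a-2}-\frac\delta4|x|^{-5/2}$. So $g^6\ge\phi\Delta g$ for $|x|\le r_0(\delta,a)$, and $\Delta g\le0$ in the rest of $Q_4$ if $c$ is small. For small $\delta$ and $c$, the truncations $u\wedge j$ are therefore positive supersolutions in $Q_4$ with $\inf_{Q_1}(u\wedge j)<1$. However, $\int_{Q_2}(u\wedge j)^{p_0}\to\infty$.
\end{remark}

\section{H\"older estimates}\label{sec:Holder}

We iterate Theorem~\ref{thm:WHI}(ii) in rectangles whose shape follows the oscillation.

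\begin{proof}[Proof of Theorem~\ref{thm:Holder}]
Truncating $u$ at the levels $\pm H$ does not change it in $Q_1$. By \eqref{eq:mu}, it changes the right-hand side in $Q_{3/4}$ by at most $C(H)+C\,T[u\one_{\R^n\setminus Q_1}]$. We may thus assume that $|u|\le H$ in $\R^n$ and that $u$ is a weak solution in $Q_{3/4}$ with $\|f\|_{L^q(Q_{3/4})}\le C(H)$.

Let $K$ be given by Theorem~\ref{thm:WHI}(ii) for $\varepsilon=1/2$, and let $\eta=1-1/(2K)$. All choices below depend on the parameters only through $n,\Lambda,q,s_0,m,\kappa$ and $K$, so they are robust. Fix $x_0\in\overline Q_{1/2}$. With $R\ge2K$ and $r_0\in(0,1]$ to be chosen, set for $j\in\mathbb Z$
\[
\omega_j=2H\eta^j,\qquad\lambda_j=\frac{\omega_{j-1}}{2K},\qquad r_j=r_0R^{-mj},\qquad M_j=M_{r_j}^{\lambda_j}(x_0).
\]
The ratio of corresponding sides of $M_{j-1}$ and $M_j$ lies between $R$ and $\Theta:=(2R^m)^{1/s_0}$. We take $r_0$ so small that $M_0\subset Q_{3/4}$, and claim that
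\begin{equation}\label{eq:osc}
\osc_{M_j}u\le\omega_j\quad\text{for all }j\in\mathbb Z.
\end{equation}
This is clear for $j\le0$. Let $j\ge1$, and assume it for all smaller indices. The function
\[
v=S_{x_0,\lambda_j,r_j}\Big(u-\inf_{M_{j-1}}u\Big)
\]
is a weak solution in $Q_R$, and $0\le v\le2K$ there. After replacing $v$ by $2K-v$ if necessary, we have $|Q_1\cap\{v\ge K\}|\ge\frac12|Q_1|$.

For $i\ge1$ the induction hypothesis gives $v_-\le\omega_{j-i-1}/\lambda_j\le2^{i+1}K$ in $Q_{R^{i+1}}$. Hence, by \eqref{eq:mu},
\[
T[v_-]\le2n\sum_{i=1}^\infty(2^{i+1}K)^m(R^i/2)^{-s_0}\quad\text{a.e.\ in }Q_K.
\]
We fix $R$, independently of $H$ and $j$, so large that $\|T[v_-]\|_{L^q(Q_K)}\le1/(2K)$ and $R^\kappa\ge2^{n/s_0}$. By \eqref{eq:scaling} and $1-B/q\ge B\kappa\ge\kappa/m$, the right-hand side $\tilde f$ of the equation for $v$ satisfies
\[
\|\tilde f\|_{L^q(Q_K)}\le\lambda_j^{1-\frac1q\sum_k\frac1{s_k}}\,r_j^{1-B/q}\,\|f\|_{L^q(Q_{3/4})}\le C(H)\,2^{jn/s_0}R^{-\kappa j}r_0^{\kappa/m}.
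\]
This is at most $1/(2K)$ if $r_0$ is small, depending on $H$ but not on $j$. Theorem~\ref{thm:WHI}(ii) now gives $v\ge1$ in $Q_1$. Therefore $\osc_{M_j}u\le(2K-1)\lambda_j=\omega_j$, which proves \eqref{eq:osc}.

For $j\ge0$, the rectangle $M_j$ contains $x_0+Q_{c\Theta^{-j}}$ with $c=c(H)>0$. So \eqref{eq:osc} implies the estimate with $\alpha=\log(1/\eta)/\log\Theta$.
\end{proof}

\section{Discontinuous solutions}\label{sec:counter}

By Fubini's theorem, a weak solution in some of the variables is a weak solution in all of them, whatever the parameters of the remaining directions. To prove Theorem~\ref{thm:sharp}, we may therefore keep only the directions that are counted in $\beta$. Thus we assume in this section that
\begin{equation}\label{eq:bad}
s_1=\dots=s_n=1,\qquad p_1<p_k\ \text{ for }k\ge2,\qquad B=\sum_{k=1}^n\frac1{p_k}>1.
\end{equation}
In particular $n\ge2$. Let $\Omega=\R^n\setminus\R e_1$. We first construct a function $u$ and a flux $\sigma$ for which the sum $\sum_k\sigma_k\partial_ku$ has the right size, although single terms may be negative.

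\begin{lemma}\label{lem:pair}
There are smooth functions $u:\Omega\to\R$, $\sigma:\Omega\to\R^n$, $E:\Omega\to(0,\infty)$ and constants $C,\delta>0$ such that:
\begin{enumerate}[\upshape(a)]
\item $|\partial_ku|\le CE^{1/p_k}$, $|\sigma_k|\le CE^{1-1/p_k}$ and $\sigma\cdot\nabla u\ge E/C$ in $\Omega$;
\item $E\in L^1_{\mathrm{loc}}(\R^n)$, $u\in L^\infty(\R^n)\cap W^{1,1}_{\mathrm{loc}}(\R^n)$, and $\dv\sigma=0$ in $\mathcal D'(\R^n)$;
\item the open sets $\{u>2\delta\}$ and $\{u<-2\delta\}$ both meet every neighborhood of $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $0<p_1(B-1)<n-1$, we can define $\gamma>0$ by
\begin{equation}\label{eq:gamma}
(1+\gamma)\,p_1(B-1)=\gamma\,(n-1).
\end{equation}
For $t\in\R$ and $r>0$ set
\[
\omega=(\cosh t)^{-\gamma},\qquad E=r^{-1}(\cosh t)^{-(1+\gamma)p_1},\qquad\rho_k=\omega E^{-1/p_k}=r^{1/p_k}(\cosh t)^{b_k},
\]
where $b_k=(1+\gamma)p_1/p_k-\gamma$. Then $b_1=1$, and $b_k<p_1/p_k$ for $k\ge2$. With $\vartheta=(\vartheta_2,\dots,\vartheta_n)\in\mathbb S^{n-2}$, we introduce coordinates $(t,r,\vartheta)$ by
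\[
x_1=r^{1/p_1}\sinh t,\qquad x_k=\rho_k\vartheta_k\quad(k\ge2).
\]
This is a bijection onto $\Omega$. Indeed, given $x\in\Omega$, we have to solve $\sum_{k\ge2}x_k^2/\rho_k^2=1$. If $x_1=0$, then $t=0$ and there is a unique solution $r$. If $x_1\ne0$, then $t$ has the sign of $x_1$, and
\[
\rho_k=|x_1|^{p_1/p_k}(\cosh t)^{b_k}|\sinh t|^{-p_1/p_k}\qquad(k\ge2)
\]
decreases strictly from $\infty$ to $0$ as $|t|$ increases. This formula also shows that $t\to\pm\infty$ when $x$ approaches a point of the axis with $\pm x_1>0$.

Consider the Jacobian matrix with respect to $t$, $\log r$ and an orthonormal frame $(\tau^i)$ of the sphere, and divide its $k$-th row by $\rho_k$. The columns become
\[
\big(1,\ (b_k\vartheta_k\tanh t)_{k\ge2}\big),\qquad\big(p_1^{-1}\tanh t,\ (\vartheta_k/p_k)_{k\ge2}\big),\qquad(0,\tau^i).
\]
They are bounded, and their determinant is, up to sign,
\[
\Delta=\sum_{k\ge2}\vartheta_k^2\Big(\frac1{p_k}-\frac{b_k}{p_1}\tanh^2t\Big).
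\]
Since $b_k<p_1/p_k$, we have $1/C\le\Delta\le C$. So the coordinates are smooth and $|\partial t/\partial x_k|\le C/\rho_k$. By \eqref{eq:gamma} we have $E\omega^{-1}\prod_k\rho_k=\omega^{n-1}E^{1-B}=r^{B-1}$, and therefore
\begin{equation}\label{eq:volume}
\frac{E}{\omega\Delta}\,\d x=r^{B-2}\,\d t\,\d r\,\d\vartheta.
\end{equation}

Now define
\[
u=\int_0^t(\cosh\tau)^{-\gamma}\,\d\tau,\qquad\sigma=\frac{E}{\omega\Delta}\,\frac{\partial x}{\partial t}.
\]
Then $|\partial_ku|\le C\omega/\rho_k$, $|\sigma_k|\le CE\rho_k/\omega$ and $\sigma\cdot\nabla u=E/\Delta$. This is (a).

The coordinate $r$ is bounded on bounded subsets of $\Omega$: use $x_1$ if $|t|\ge1$, and $(x_2,\dots,x_n)$ if $|t|\le1$. Since $B>1$ and $\int_\R\omega\,\d t<\infty$, \eqref{eq:volume} gives $E\in L^1_{\mathrm{loc}}(\R^n)$. By (a), $\nabla u$ and $\sigma$ are locally integrable as well. The function $u$ is bounded and extends continuously to $\R^n\setminus\{0\}$. It is thus locally absolutely continuous on almost all lines parallel to the axes, and $u\in W^{1,1}_{\mathrm{loc}}(\R^n)$. For $\varphi\in C_c^\infty(\R^n)$, \eqref{eq:volume} gives
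\[
\int_{\R^n}\sigma\cdot\nabla\varphi\,\d x=\int_{\mathbb S^{n-2}}\int_0^\infty r^{B-2}\int_\R\frac{\d}{\d t}\varphi(x(t,r,\vartheta))\,\d t\,\d r\,\d\vartheta=0,
\]
because $|x_1|\to\infty$ as $|t|\to\infty$. This proves (b). For (c), take $t=\pm1$ and let $r\to0$.
\end{proof}

\begin{remark}
For $\bp=(3/2,2)$ there is a variant in closed form, for which (a) can be checked by hand. With $D=x_1^2+|x_2|^{8/3}$, take
\[
u=\int_0^{x_1|x_2|^{-4/3}}\frac{\d\tau}{(1+\tau^2)^2},\qquad\sigma=(\partial_2,-\partial_1)\frac{x_2^3}{D},\qquad E=\frac{x_2^6}{D^3}.
\]
Then $\nabla u=D^{-2}(x_2^4,-\frac43x_1x_2^3)$ and $\sigma\cdot\nabla u=E/3$.
\end{remark}

Next we add fine oscillations to make every term $\sigma_k\partial_ku$ positive.

\begin{proposition}\label{prop:counter}
Assume \eqref{eq:bad}. There are $\Lambda\ge1$, coefficients $a_k$ and a bounded weak solution $U$ in $Q_3$, with $f=0$, such that $\osc_{Q_R}U\ge2\delta$ for all $R\in(0,3)$.
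\end{proposition}

\begin{proof}
We call a closed, possibly degenerate segment in $\R^n\times\R^n$ \emph{compatible} if the difference $(\xi',\sigma')$ of its endpoints satisfies $\xi'\cdot\sigma'=0$. For $x\in\Omega$, the linear map
\[
N_x(\xi,\sigma)=\big((E(x)^{-1/p_k}\xi_k)_k,\ (E(x)^{1/p_k-1}\sigma_k)_k\big)
\]
and its inverse preserve compatibility. For $\ell\in\N$ let
\[
\cG_\ell=\{(\xi,\sigma):|\xi_k|<\ell,\ |\sigma_k|<\ell,\ \xi_k\sigma_k>1/\ell\text{ for all }k\},
\]
and let $\cH_\ell$ be the union of all compatible segments with both endpoints in $\cG_\ell$. The sets $\cH_\ell$ are bounded, open and increasing. By Lemma~\ref{lem:alg2} they cover $\{\xi\cdot\sigma>0\}$. For the pair $(u,\sigma)$ of Lemma~\ref{lem:pair}, the values of
\[
\Phi(x)=N_x(\nabla u(x),\sigma(x))
\]
lie in a compact subset of $\{\xi\cdot\sigma>0\}$, and hence in one $\cH_\ell$. We fix this $\ell$ and drop the index.

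\emph{Step 1: one modification.} Let $(u,\sigma)$ be any smooth pair on $\Omega$ for which $\Phi$ takes values in $\cH$, and consider the open set $O=\{x\in\Omega\cap Q_3:\Phi(x)\notin\overline\cG\}$. Let $x_0\in O$. There are $\theta\in(0,1)$ and $(\xi',\sigma')$ with $\xi'\cdot\sigma'=0$ such that the segment
\[
\Phi(x_0)+[-\theta,1-\theta]\,N_{x_0}(\xi',\sigma')
\]
lies in $\cH$ and has its endpoints in $\cG$. Choose a unit vector $\zeta\perp\sigma'$ with $\xi'=|\xi'|\zeta$; if $\xi'=0$, this is possible because $n\ge2$. Mollifying a sawtooth function gives a smooth periodic $g$ such that $g'\in[-\theta,1-\theta]$ everywhere and $g'\in\{-\theta,1-\theta\}$ on at least nine tenths of each period. Let $V\Subset O$ be a ball centered at $x_0$, and let $\chi\in C_c^\infty(V;[0,1])$ equal $1$ on nine tenths of $V$. Put
\[
\phi(x)=\varepsilon\chi(x)g(\zeta\cdot x/\varepsilon),\qquad\tilde u=u+|\xi'|\phi,\qquad\tilde\sigma=\sigma+(\zeta\cdot\nabla\phi)\sigma'-(\sigma'\cdot\nabla\phi)\zeta.
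\]
Then $\dv(\tilde\sigma-\sigma)=0$, $\tilde u-u=O(\varepsilon)$ and
\[
(\nabla\tilde u,\tilde\sigma)=(\nabla u,\sigma)+\chi\,g'(\zeta\cdot x/\varepsilon)\,(\xi',\sigma')+O(\varepsilon).
\]
The maps $x\mapsto\Phi(x)$ and $x\mapsto N_x$ are continuous, and $\cG,\cH$ are open. So, for every sufficiently small $V$ and then all sufficiently small $\varepsilon$, the new map $\tilde\Phi$ takes values in $\cH$ everywhere, and in $\cG$ on at least half of $V$.

By Vitali's covering theorem, finitely many disjoint such balls cover at least half of $O$. Modify the pair in each of them. The new pair is smooth, agrees with the old one outside a compact subset of $O$, and its exceptional set $\tilde O\subset O$ satisfies $|\tilde O|\le\frac34|O|$. Moreover, $\|\tilde u-u\|_\infty$ is as small as we wish.

\emph{Step 2: the limit.} Starting from the pair $(u,\sigma)$ of Lemma~\ref{lem:pair}, repeat Step 1 to obtain pairs $(u^j,\sigma^j)$ with $\sum_j\|u^{j+1}-u^j\|_\infty\le\delta$. At almost every point of $Q_3$, the sequence $(\nabla u^j,\sigma^j)$ is eventually constant. Also $|\partial_ku^j|\le\ell E^{1/p_k}$ and $|\sigma^j_k|\le\ell E^{1-1/p_k}$. Hence $u^j\to U$ uniformly and, by dominated convergence, $\partial_ku^j\to\partial_kU$ in $L^{p_k}(Q_3)$ and $\sigma_k^j\to\Sigma_k$ in $L^{p_k/(p_k-1)}(Q_3)$. The limit satisfies $\dv\Sigma=0$ and
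\[
(\hat\xi,\hat\sigma):=N_x(\nabla U,\Sigma)\in\overline\cG\quad\text{a.e.\ in }Q_3.
\]
Thus $\hat\xi_k$ and $\hat\sigma_k$ have the same sign, and their moduli lie in $[\ell^{-2},\ell]$. The coefficients
\[
a_k=\frac{\Sigma_k}{J_k(\partial_kU)}=\frac{\hat\sigma_k}{J_k(\hat\xi_k)},
\]
extended by $1$ outside $Q_3$, therefore lie in $[\Lambda^{-1},\Lambda]$ for some $\Lambda$. By mollification, $\dv\Sigma=0$ gives $\cE(U,\varphi)=0$ for all test functions in $Q_3$. The bound on the oscillation follows from $|U-u|\le\delta$ and Lemma~\ref{lem:pair}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Multiply $U$ by a function in $C_c^\infty(Q_3)$ that equals $1$ on $Q_2$. This proves (i). Proposition~\ref{prop:conv} provides uniformly bounded solutions to nonlocal equations, with a common $\Lambda$, that converge to $U$ in $L^1$. If they were equicontinuous in $Q_{1/2}$, then $U$ would have a continuous representative there. This proves (ii).
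\end{proof}

\appendix

\section{Algebraic inequalities}\label{app:alg}

Let $p>1$ and $J(t)=|t|^{p-2}t$. By convexity, for $a,b\in\R$,
\begin{equation}\label{eq:convex}
J(a)(a-b)\ge\frac{|a|^p-|b|^p}{p}\ge\frac{2^{1-p}}p|a-b|^p-2|b|^p.
\end{equation}

\begin{lemma}\label{lem:alg1}
For $i=1,2$ let $v_i,\psi_i\in\R$, $w_i=\psi_i-v_i$ and $\varphi_i=(w_i)_+$. Then
\[
-J(v_1-v_2)(\varphi_1-\varphi_2)\ge\frac{2^{1-p}}p|\varphi_1-\varphi_2|\,|w_1-w_2|^{p-1}-2|\psi_1-\psi_2|^p\,\one_{\{\varphi_1+\varphi_2>0\}}.
\]
\end{lemma}

\begin{proof}
We have $\varphi_1-\varphi_2=\theta(w_1-w_2)$ for some $\theta$ with $0\le\theta\le\one_{\{\varphi_1+\varphi_2>0\}}$. Apply \eqref{eq:convex} to $a=v_1-v_2$ and $b=\psi_1-\psi_2$, and multiply by $\theta$.
\end{proof}

\begin{lemma}\label{lem:alg2}
Let $\xi,\sigma\in\R^n$ with $\xi\cdot\sigma>0$. There are $\xi',\sigma'\in\R^n$ with $\xi'\cdot\sigma'=0$ such that
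\[
(\xi_k+\xi'_k)(\sigma_k+\sigma'_k)>0\quad\text{and}\quad(\xi_k-\xi'_k)(\sigma_k-\sigma'_k)>0\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
Let $\pi_k=\xi_k\sigma_k$. If all $\pi_k>0$, take $\xi'=\sigma'=0$. Otherwise put $c_k=\varepsilon-\pi_k$ if $\pi_k\le0$, and $c_k=-\theta\pi_k$ if $\pi_k>0$. Since $\sum_k\pi_k>0$, we can choose $\varepsilon>0$ and $\theta\in(0,1)$ such that $\sum_kc_k=0$.

If $\pi_k\ne0$, let $t_k=(-c_k/\pi_k)^{1/2}$, $\xi_k'=t_k\xi_k$ and $\sigma_k'=-t_k\sigma_k$. Both products then equal $\pi_k+c_k>0$. If $\xi_k=0$, let $\sigma'_k=|\sigma_k|+1$ and $\xi'_k=\varepsilon/\sigma_k'$. The products are then $\xi'_k(\sigma'_k\pm\sigma_k)>0$. The case $\sigma_k=0$ is symmetric. In all cases $\xi'_k\sigma'_k=c_k$, so $\xi'\cdot\sigma'=0$.
\end{proof}

\section{Convergence to the local equation}\label{app:conv}

The following argument is a variant of the Bourgain--Brezis--Mironescu limit; compare \cite{CF}.

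\begin{proposition}\label{prop:conv}
Let $U$ be bounded and compactly supported, with $\partial_kU\in L^{p_k}(\R^n)$ for all $k$. Suppose that $U$ is a weak solution in $Q_2$ for $\bs=(1,\dots,1)$, coefficients $a_k$ and $f=0$. For each $s\in(0,1)$ there is a weak solution $u_s$ in $Q_1$ for the orders $(s,\dots,s)$, the coefficients $\frac{p_k}4(a_k(x)+a_k(y))$ and $f=0$, such that $|u_s|\le\|U\|_\infty$ and $u_s\to U$ in $L^1(\R^n)$ as $s\nearrow1$.
\end{proposition}

\begin{proof}
With $\mu_k$ of order $s$, let
\[
\cF_s(v)=\frac12\sum_{k=1}^n\int_{\R^n}a_k(x)\int_{\R^n}|v(y)-v(x)|^{p_k}\mu_k(x,\d y)\,\d x,\qquad\cF(v)=\sum_{k=1}^n\frac1{p_k}\int_{\R^n}a_k|\partial_kv|^{p_k}\,\d x.
\]
Write $D_k^hv=(v(\cdot+he_k)-v)/h$. The measures $\pi_{k,s}(\d h)=\frac12p_k(1-s)|h|^{p_k(1-s)-1}\d h$ on $(-1,1)$ have mass one and converge weakly to $\delta_0$ as $s\nearrow1$. We have
\begin{equation}\label{eq:Fs}
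\cF_s(v)=\sum_{k=1}^n\frac s{p_k}\int_{-1}^1\int_{\R^n}a_k|D_k^hv|^{p_k}\,\d x\,\pi_{k,s}(\d h)+\mathcal R_s(v),
\end{equation}
where $0\le\mathcal R_s(v)\le C(1-s)\sum_k\|v\|_{L^{p_k}}^{p_k}$. Since $D_k^hU\to\partial_kU$ in $L^{p_k}$ as $h\to0$, it follows that $\cF_s(U)\to\cF(U)$.

Minimize $\cF_s$ among the functions that equal $U$ outside $Q_1$. Truncation at $\pm\|U\|_\infty$ does not increase $\cF_s$. So Lemma~\ref{lem:transl}, the Kolmogorov--Riesz theorem and Fatou's lemma give a minimizer $u_s$ with $|u_s|\le\|U\|_\infty$. Its Euler--Lagrange equation is the stated one.

As $\cF_s(u_s)\le\cF_s(U)$, Lemma~\ref{lem:transl} shows that every sequence $s\nearrow1$ has a subsequence along which $u_s\to v$ in $L^1(\R^n)$, where $v=U$ outside $Q_1$. The functions $\int D_k^hu_s\,\pi_{k,s}(\d h)$ are bounded in $L^{p_k}$ and converge to $\partial_kv$ as distributions. Jensen's inequality in \eqref{eq:Fs} and weak lower semicontinuity give $\cF(v)\le\liminf\cF_s(u_s)\le\cF(U)$. On the other hand, $v-U$ is a test function in $Q_2$. By strict convexity, $\cF(v)\ge\cF(U)$, with equality only if $\nabla v=\nabla U$. Hence $v=U$.
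\end{proof}

\end{document}
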